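# Residual Correlations in the Temperature Chaos of 1+1 Dimensional Directed Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two continuum directed paths of length $L$ are placed in the same $1+1$ dimensional white-noise potential, at any two distinct temperatures. We prove that the normalized correlation of their free energies decays as $L^{-1/3}$ and that their mean overlap grows as $L^{1/3}$, up to a factor $\exp[C(\ln\ln L)^2]$. The same laws hold if the potential is perturbed. This establishes the exponent conjectured by da Silveira and Bouchaud from a $1+\varepsilon$ expansion, together with their explanation by accidental intersections. The decorrelation starts at short scales, where the roughness of the path density records the temperature.

---

A system with quenched disorder typically has many distant configurations of nearly equal free energy. A small change of temperature can reorder them, so that a large sample settles into an unrelated state. This is *temperature chaos* (TC); its counterpart for a change of the random potential is *disorder chaos* (DC) [1,2]. Scaling arguments give the overlap length at which chaos sets in. They say less about the *weak correlation regime* beyond that length, where the question is how much memory survives.

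For directed paths in $1+1$ dimensions, Fisher and Huse proposed that the free energy correlation decays as $L^{-4/3}$ [2]. The simulations of Ref. [3] did not reach this regime. Da Silveira and Bouchaud [4] computed the decay on a Berker lattice to first order in $\varepsilon=d-1$. They attributed it to accidental intersections and conjectured $L^{-1/3}$ in $1+1$ dimensions.

Rigorous work has mostly concerned DC: its relation to superconcentration [5], its onset for geodesics [6], and the noise sensitivity of passage times [7]. The closest result on TC is due to Ganguly, Ginsburg and Himwich [8]. They proved that two continuum free energies become asymptotically independent when the *ratio of the temperatures diverges*, and conjectured that a far smaller difference suffices. Here we treat every fixed ratio other than one, and determine the decay exponent.

We first recall the heuristic picture [4]. Two unrelated paths wander over a width $L^{2/3}$, and so meet about $L^{1/3}$ times. If each meeting contributes a finite amount to the covariance, division by the variance $L^{2/3}$ gives a correlation $L^{-1/3}$. The difficulty is that paths in the same potential are attracted to the same places. At equal temperatures their overlap is of order $L$, and a change of temperature brings no fresh randomness to separate them.

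Our argument expands each free energy in multiple integrals of the potential. Almost all the variance lies in terms with very many points. In such a term, the fraction of points carrying a high spatial frequency is nearly deterministic, and its value depends on the temperature. The two free energies are therefore nearly orthogonal. This crude estimate decouples the paths at each scale, and multiplying over scales gives the exact exponent.

We now define the model. Let $\xi$ be space-time white noise, and let $Z(s,x;t,y)$ be the fundamental solution of the Itô equation
$$\partial_tZ=\tfrac12\partial_y^2Z+\beta\,\xi Z,\qquad \beta=1/T.$$
The free energy (up to its sign) and the density of the path at time $t$ are
$$F=\frac1\beta\ln Z(0,0;L,0),\qquad \mu(t,x)=\frac{Z(0,0;t,x)\,Z(t,x;L,0)}{Z(0,0;L,0)}.\tag{1}$$
Put $\xi_\sigma=\sigma\xi+\sqrt{1-\sigma^2}\,\eta$, where $\eta$ is an independent white noise. Primed quantities refer to a second path, at inverse temperature $\beta'$ in the potential $\xi_{\rho_1}$. Pure TC corresponds to $\rho_1=1$. With $\langle\cdot,\cdot\rangle$ the space-time $L^2$ product, the correlation and the mean overlap are
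$$\rho=\frac{\operatorname{Cov}(F,F')}{\sqrt{\operatorname{Var}F\,\operatorname{Var}F'}},\qquad \mathcal I(\rho_1)=\mathbb E\langle\mu,\mu'\rangle .$$
Thus $\mathcal I(0)$ counts the accidental intersections of independent paths.

**Theorem.** *Fix $\beta,\beta'>0$ and $0<\rho_1\le1$, with $\beta\ne\beta'$ or $\rho_1<1$. There are constants $c,C>0$ such that, for all large $L$,*
$$cL^{1/3}\le\mathcal I(0)\le\frac{\operatorname{Cov}(F,F')}{\rho_1}\le\mathcal I(\rho_1)\le L^{1/3}e^{C(\ln\ln L)^2},\tag{2}$$
*and consequently*
$$cL^{-1/3}\le\rho\le L^{-1/3}e^{C(\ln\ln L)^2}.\tag{3}$$

The proof uses five known facts, each about a single temperature. Write $Z(s,x;t,y)=p_{t-s}(y-x)\,e^{H(s,x;t,y)}$, where $p$ is the heat kernel.

(i) $Z$ is positive and continuous, obeys the Chapman–Kolmogorov equation, and depends only on the noise between times $s$ and $t$. For $y>y'$, the ratio $Z(s,x;t,y)/Z(s,x;t,y')$ increases with $x$. The field $H$ is covariant under translations, reflections and shears of the noise [9].

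(ii) For $t\ge1$, the variable $t^{-1/3}[H(0,0;t,0)+\beta^4t/24]$ has exponential tail bounds uniform in $t$. It has a Tracy–Widom limit [10]. Hence $\operatorname{Var}F\asymp L^{2/3}$, and Eq. (3) follows from Eq. (2).

(iii) For all $t>0$, the oscillation of $H(0,0;t,\cdot)$ on an interval of length $w$ exceeds $\lambda\sqrt w$ with probability at most $Ce^{-c\lambda^2}$ [11].

(iv) For $\lambda>0$ there is a coupling of two-sided Brownian motions $W_-$ and $W_+$, of variance $\beta^2$ and drifts $-\lambda$ and $+\lambda$, that is jointly stationary. That is, evolving $e^{W_\pm}$ with one independent noise preserves their joint law, up to multiplicative constants. Moreover, $W_-$ on $[0,\infty)$ is independent of $W_+$ on $(-\infty,0]$. This is read off the explicit formula in Theorem 1.1 of Ref. [12].

(v) Under KPZ scaling, $H(0,0;t,\cdot)$ converges in law, locally uniformly, to the stationary Airy$_2$ process [13]. That process is symmetric and mixing, and its increments are locally absolutely continuous with respect to Brownian motion [14].

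We also need some Gaussian calculus [15]. Write $(X,Y)=\mathbb EXY$ for functionals of $\xi$, and $D$ for the Malliavin derivative. Let $N$ multiply the $n$-fold integral in the Wiener expansion by $n$. Given a bounded operator $\Theta\ge0$ on $L^2(\mathbb R^2)$, let $B$ act on the $n$-point kernel as $\Theta_1+\dots+\Theta_n$. Set $Q=e^{-a-s\Theta}$ and $\tilde\xi=Q\xi+\sqrt{1-Q^2}\,\eta$. Comparing kernels order by order gives
$$\begin{aligned}(X,Ne^{-aN-sB}Y)&=\mathbb E\langle DX(\xi),Q\,DY(\tilde\xi)\rangle,\\ (X,Be^{-aN-sB}Y)&=\mathbb E\langle DX(\xi),\Theta Q\,DY(\tilde\xi)\rangle.\end{aligned}\tag{4}$$
The first line, at $s=0$, integrates to the familiar identity [5]
$$\operatorname{Cov}\big(X(\xi),Y(\xi_{\rho_1})\big)=\int_0^{\rho_1}\mathbb E\langle DX(\xi),DY(\xi_\sigma)\rangle\,d\sigma .\tag{5}$$
For the free energy, $DF=\mu$ (see, e.g., Ref. [16]). The second derivative $D^2F$ is $\beta$ times the thermal covariance of the occupation measure, so it is a nonnegative Hilbert–Schmidt operator.

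Throughout, constants depend only on $\beta,\beta',\rho_1$. The letter $M$ denotes a fixed power of $\ln L$, which may change between lines. A quantity is *negligible* if it decays faster than every power of $L$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability, uniformly in the parameters involved.

We begin with bounds on densities of the form
$$\nu_{y_0}(y)\propto\exp\!\big[A(y)-(y-y_0)^2/2v\big],\tag{6}$$
where $A$ is a sum of two processes obeying the bound in (iii). The density $\mu(t,\cdot)$ has this form with $y_0=0$ and $v=t(L-t)/L\in[\ell/2,\ell]$, where from now on $\ell=\min(t,L-t)$.

Take $\frac12\le v\le L$, and put $r=v^{2/3}$ and $u=(y-y_0)/r$. Applying (iii) on the intervals $|u|\le2^n$ gives a variable $S$ with Gaussian tail bounds such that, for all $y$,
$$|A(y)-A(y_0)|\le S\sqrt r\,(1+|u|),\qquad\text{while}\qquad \frac{(y-y_0)^2}{2v}=\frac{\sqrt r\,u^2}{2}.\tag{7}$$
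In particular $\nu_{y_0}(y)\le Ce^{-cu^2}$ when $1+S\le|u|/100$. We may also restrict the normalizing integral to an interval of length $\delta\le1$ next to $y$, on the side of $y_0$. This gives $\nu_{y_0}(y)\le C\delta^{-1}e^{S'\sqrt\delta}$, where $S'$ also has Gaussian tail bounds. Using $\delta=1$ and $\delta=\ln^{-2}L$, together with Eq. (7), we obtain for each $y$
$$\|\nu_{y_0}(y)\|_n\le C_ne^{-c_nu^2},\qquad \nu_{y_0}(y)\le M\ \text{ w.o.p.},\tag{8}$$
$$|\ln\nu_{y_0}(y)|\le M\sqrt r\ \text{ w.o.p., if }|u|\text{ is at most a power of }\ln L.\tag{9}$$

For $v<1$, let $b$ be the Gaussian density in Eq. (6). Jensen's inequality gives $\nu_{y_0}(y)\le b(y)\exp[A(y)-\int bA]$. Altogether,
$$\mathbb E\int\mu(t,x)^2dx\le C(\ell^{2/3}+\ell^{-1/2}).\tag{10}$$
Times with $\ell\le2$ therefore contribute $O(1)$ to any mean overlap. At other times, points outside the *tube* $|x|\le\ell^{2/3}\ln L$ contribute negligibly. The moment bounds in Eq. (8) also let us discard events of negligible probability inside the averages below.

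We first prove that *accidental intersections give a lower bound*. By Eq. (5),
$$\operatorname{Cov}(F,F')=\int_0^{\rho_1}\mathcal I(\sigma)\,d\sigma .$$
Differentiating once more gives $d\mathcal I/d\sigma=\mathbb E\operatorname{Tr}[D^2F(\xi)\,D^2F'(\xi_\sigma)]\ge0$, as in Hu's inequality for convex functions [17]. This proves the two middle inequalities in Eq. (2).

To bound $\mathcal I(0)=\langle\mathbb E\mu,\mathbb E\mu'\rangle$, fix $t/L\in(0,1)$. Write $\mu(t,\cdot)=\nu_0$ and move the center $y_0$ in Eq. (6), keeping $A$ fixed. Since $A$ is stationary, $\mathbb E\nu_{y_0}(y_0+x)=\mathbb E\mu(t,x)$. Let $\Gamma(y_0)$ be the mass that $\nu_{y_0}$ gives to $(-\infty,y_0+x]$. The measures $\nu_{y_0}$ increase stochastically with $y_0$, so $d\Gamma/dy_0\le\nu_{y_0}(y_0+x)$. Hence, for any $R>0$,
$$R\,\mathbb E\mu(t,x)\ge\mathbb E[\Gamma(R)-\Gamma(0)]_+.\tag{11}$$

Now measure lengths in units of $L^{2/3}$. By (v), Eq. (7) and Laplace's method, the measures $\nu_0$ and $\nu_{hL^{2/3}}$ converge jointly in law to point masses at $\iota(0)$ and $\iota(h)$. Here $\iota(h)$ maximizes a sum of two independent rescaled Airy processes minus a parabola centered at $h$.

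Local absolute continuity makes this maximizer unique, and gives $\iota(0)\neq0$ almost surely. Symmetry and mixing then give $\mathbb P[\iota(0)>0,\ \iota(h)<h]\to\frac14$ as $h\to\infty$. Choose $h,\alpha>0$ such that
$$\mathbb P[\iota(0)>\alpha,\ \iota(h)<h-\alpha]>\tfrac18 .$$
For large $L$, Eq. (11) gives $\mathbb E\mu(t,x)\ge L^{-2/3}/8h$ for all $|x|\le\alpha L^{2/3}$. The same argument applies to $\mu'$. Fatou's lemma in the variable $t/L$ yields $\mathcal I(0)\ge cL^{1/3}$.

The upper bound takes four steps. The first is a *factorization over scales* of the path density. Let $(t,x)$ lie in the tube, and choose scales $1\le\ell_0<\dots<\ell_m\le\ell/2$ with $K_j=\ell_{j+1}/\ell_j\ge2$. We construct random variables $\chi_j\in[0,1]$ such that
$$\mu(t,x)\le L^{-10}+M\prod_{j<m}\chi_j\ \text{ w.o.p.},\qquad \mathbb E\chi_j\le MK_j^{-2/3},\tag{12}$$
with $M$ independent of the scales. Each $\chi_j$ will be a function of at most $CK_j^{2/3}$ point-to-point free energies across the two slabs $\ell_j\le|t'-t|\le\ell_{j+1}$. Its Lipschitz constant in each of them will be at most $C\ell_j^{-1/3}$.

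Move the origin to $(t,x)$. Write $\mu(0,y)/\mu(0,0)=e^{f(y)+g(y)}$, where $f$ and $g$ come from the past and future factors in Eq. (1). Put $r_j=\ell_j^{2/3}$ and $w=r_{j+1}\ln^2L$. On the grid $y\in r_j\mathbb Z$, $|y|\le r_{j+1}$, define
$$f_j(y)=\ln\frac{Z(-\ell_{j+1},\mp w;-\ell_j,y)}{Z(-\ell_{j+1},\mp w;-\ell_j,0)},$$
with the upper sign for $y\ge0$. Define $g_j$ by time reflection. We claim that, w.o.p. on the grid,
$$f\ge f_j-M\sqrt{r_j},\qquad g\ge g_j-M\sqrt{r_j}.\tag{13}$$

By symmetry it suffices to treat $f$ with $y>0$. Consider the path from the initial point to the origin. Its position at time $-\ell_{j+1}$ has a law of the form (6), with $v\asymp\ell_{j+1}$ and $|y_0|\le r_{j+1}\ln L$. So w.o.p. it lies to the right of $-w$ with thermal probability at least $\frac12$. The monotonicity in (i) gives
$$e^{f(y)}\ge\frac12\,\frac{Z(P;0,y)}{Z(P;0,0)},\qquad P=(-\ell_{j+1},-w).$$
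Next, the ratio $Z(P;-\ell_j,y)\,Z(-\ell_j,y;0,y)/Z(P;0,y)$ is a density of the form (6), evaluated at $y$, with $v\asymp\ell_j$ and $|y-y_0|\le Mr_j$. By Eq. (9), its logarithm is $O(M\sqrt{r_j})$. By (ii), $\ln Z(-\ell_j,y;0,y)$ equals a constant independent of $y$, to the same accuracy. Using these two facts at $y$ and at $0$ proves Eq. (13).

If $\mu(0,0)>L^{-10}$, then Eq. (8) forces $f+g\le11\ln L$ on all the grids, w.o.p. By Eq. (13), $\max(f_j+g_j)\le M_1\sqrt{r_j}$ for a fixed power $M_1$ of $\ln L$. Define
$$\chi_j=\min\Big\{1,\ \big[M_1+1-r_j^{-1/2}\max(f_j+g_j)\big]_+\Big\}.$$
This gives the first part of Eq. (12) and the stated Lipschitz property.

To bound $\mathbb E\chi_j$, we use a comparison with stationary profiles taken from Ref. [18]. Start the pair in (iv) at time $-\ell_{j+1}$, with $\lambda=\ell_{j+1}^{-1/3}\ln^3L$. Let $\hat W_\pm$ be the profiles at time $-\ell_j$, normalized to vanish at $0$.

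Take a path with initial weight $e^{W_-}$ that ends at a grid point $y>0$. Its starting point has a law of the form (6), centered at $y-\lambda(\ell_{j+1}-\ell_j)$. So w.o.p. it lies to the left of $-w$ with thermal probability at least $\frac12$. Monotonicity gives $\hat W_-(y)\le f_j(y)+\ln2$. Likewise $\hat W_+(y)\le f_j(y)+\ln2$ for $y<0$. An independent pair does the same for $g_j$.

Thus, up to negligible probability, $\chi_j>0$ requires two Brownian motions to stay below $M\sqrt{r_j}$ over a length $r_{j+1}$, one on each side of the origin. Oscillations between grid points are absorbed in $M$. Each motion has variance $2\beta^2$ and outward drift $-2\lambda$, and the two are independent by (iv). The maximum of each has density at most $C(\lambda+r_{j+1}^{-1/2})$. Therefore $\mathbb E\chi_j\le Mr_j/r_{j+1}$, which completes the proof of Eq. (12).

The second step shows that *terms with few points carry little variance*. Let $F_n$ be the $n$-fold integral in the Wiener expansion of $F$. For small enough $c>0$,
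$$\sum_{1\le n\le k}\mathbb EF_n^2\le L^{1/2},\qquad k=\exp\frac{c\ln L}{\ln\ln L}.\tag{14}$$
The idea of exploiting the clustering of small spectral sets comes from Garban, Pete and Schramm [19].

We need a combinatorial fact. *Every nonempty set $\mathcal S$ of at most $k$ integers contains a point $i$ whose distances to the other points meet at most $7\log_2k$ dyadic ranges $[2^n,2^{n+1})$.*

To find $i$, start from any $i_0\in\mathcal S$, with $d_0=\infty$. Let $d_{n+1}$ be the largest distance from $i_n$ to a point of $\mathcal S$ that does not exceed $d_n/8$. If $d_{n+1}=0$, stop and set $i=i_n$. Otherwise, take the open intervals of radius $d_{n+1}/2$ around $i_n$ and around a point attaining that distance. They are disjoint, and both lie in the open interval of radius $d_n/2$ around $i_n$. Let $i_{n+1}$ be the center of one containing no more points than the other. The count is at least halved each time, so there are at most $\log_2k$ steps. Also $|i-i_n|\le\frac87d_{n+1}$.

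No point of $\mathcal S$ has a distance to $i$ in $(3d_{n+1},d_n/16)$. Such a point would be within $d_n/8$ of $i_n$, hence within $d_{n+1}$ of $i_n$, and hence within $3d_{n+1}$ of $i$. All nonzero distances therefore lie in the intervals $[d_n/16,3d_n]$, $n\ge1$. Each of these meets at most seven dyadic ranges, which proves the fact.

Now cut $[0,L]$ into unit time slabs, the last possibly shorter. Let $F=\sum F_{\mathcal S}$ be the orthogonal (Hoeffding) decomposition over sets of slabs. An $n$-fold integral involves only sets with $|\mathcal S|\le n$. For a collection $J$ of dyadic ranges, let $\mathcal T(i,J)$ consist of slab $i$ and the slabs whose distance to $i$ lies in one of these ranges. The Gaussian Poincaré inequality in slab $i$, applied to the conditional mean of $F$ given the noise in $\mathcal T(i,J)$, gives
$$\sum_{\mathcal S:\ i\in\mathcal S\subset\mathcal T(i,J)}\mathbb EF_{\mathcal S}^2\le\int_{\text{slab }i}dt\int dx\ \mathbb E\,\mu(t,x)\hat\mu(t,x).\tag{15}$$
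Here $\hat\mu$ is computed at the same $\beta$, in a potential equal to $\xi$ on $\mathcal T(i,J)$ and independent of it elsewhere.

Apply Eq. (12) to both densities, with $\ell_j=K^j$ and $m$ as large as allowed. Take $K=M^{60}$, with the $M$ of that equation. Different values of $j$ are independent. At most $2|J|$ of them involve shared noise, and for these we use $\chi_j\le1$. Each of the others contributes at most $M^2K^{-4/3}=K^{-13/10}$. In the tube, therefore,
$$\mathbb E\,\mu\hat\mu\le K^{C(1+|J|)}\,\ell^{-13/10}.$$
Sum Eq. (15) over $i$ and over all $J$ with $|J|\le7\log_2k$. There are at most $(\ln L)^{C\ln k}$ such collections. By the combinatorial fact, every nonempty set with $|\mathcal S|\le k$ is counted. The total is at most $(\ln L)^{C\ln k}L^{11/30}$, which proves Eq. (14).

The third step shows that *the local roughness reveals the temperature*. Put $\epsilon=k^{-1/4}$, which is smaller than every inverse power of $\ln L$. Let $\tau$ be spatial translation by $\epsilon$, and let $\nabla=\tau-1$. In Eq. (4) take
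$$\Theta=\tfrac12\nabla^*\nabla=1-\tfrac12(\tau+\tau^{-1}).$$
Let $\tilde\mu$ be the density at the same $\beta$ in the potential $\tilde\xi$. We claim that, for $0\le a,s\le\sqrt\epsilon$,
$$\mathbb E\langle\mu,\Theta Q\tilde\mu\rangle=\big[\beta^2\epsilon+O(M\epsilon^{5/4})\big]\,\mathbb E\langle\mu,Q\tilde\mu\rangle+O(1).\tag{16}$$

The claim rests on a local linearization, of a kind familiar for the stochastic heat equation [20]. Let $\ell\ge1$ and $|x|\le2\ell^{2/3}\ln L$. Then w.o.p.
$$\frac{\nabla\mu(t,x)}{\mu(t,x)}=\beta G(x)+O(M\epsilon^{3/4}),\qquad G(x)=\iint_{|t'-t|\le\epsilon}\nabla p_{|t-t'|}(x-y)\,\xi(dt'dy).\tag{17}$$

To prove this, set $U(t',y)=Z(0,0;t',y)/Z(0,0;t-\epsilon,x)$ for $t-\epsilon\le t'\le t$. Put $q=\ln^2L$ and $\omega(y)=e^{|y-x|/\sqrt\epsilon}$. The parabolic part of $\ln Z$ has slope at most $M$ at $x$, so (iii) gives
$$\|U(t-\epsilon,y)-1\|_q\le M|y-x|^{1/2}e^{M|y-x|}\le M\epsilon^{1/4}\omega(y).$$
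Let $\kappa=\sup\|U(t',y)-1\|_q/\omega(y)$, which is finite by Picard iteration. Heat flow for a time at most $\epsilon$ multiplies $\omega$ and $\omega^2$ by at most a constant. The mild equation and the Burkholder inequality give
$$\kappa\le M\epsilon^{1/4}+C\sqrt q\,\epsilon^{1/4}(1+\kappa),$$
so $\kappa\le M\epsilon^{1/4}$. If $G^-$ is the part of $G$ with $t'<t$, then
$$\nabla U(t,x)-\beta G^-(x)=\int\nabla p_\epsilon(x-y)\,[U(t-\epsilon,y)-1]\,dy+\beta\int_{t-\epsilon}^t\!\int\nabla p_{t-t'}(x-y)\,[U-1]\,\xi(dt'dy).$$
For $0<u\le\epsilon$, the heat kernel satisfies
$$\int|\nabla p_\epsilon(x-y)|\,\omega(y)\,dy\le C\sqrt\epsilon,\qquad \int[\nabla p_u(x-y)]^2\omega(y)^2dy\le C\min(u^{-1/2},\epsilon^2u^{-3/2}).$$
Both terms on the right therefore have $q$-norm at most $M\epsilon^{3/4}$. By Markov's inequality, $\nabla U/U=\beta G^-+O(M\epsilon^{3/4})$ w.o.p. The future factor of $\mu$ is treated by time reflection. Multiplying the two factors gives Eq. (17).

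The field $G$ is stationary and Gaussian. Its spectral density at wave number $z$ is
$$8z^{-2}\sin^2(\epsilon z/2)\,(1-e^{-\epsilon z^2}).$$
Hence $\mathbb EG^2=2\epsilon+O(\epsilon^{3/2})$, and the squared covariance of $G$ has integral $O(\epsilon^3)$. The average of $G^2$ over an interval of length $\sqrt\epsilon$ thus has standard deviation $O(\epsilon^{5/4})$. Since it is a Gaussian quadratic form, it equals $2\epsilon+O(M\epsilon^{5/4})$ w.o.p.

The corresponding field $\tilde G$ for $\tilde\xi$ satisfies $\mathbb E(G-\tilde G)^2\le C(a+s)\epsilon$. So $\tilde G=G+O(M\epsilon^{3/4})$ w.o.p. By (iii), $\mu$ and $\tilde\mu$ are w.o.p. constant on an interval of length $\sqrt\epsilon$, up to a factor $1+O(M\epsilon^{1/4})$. Cover the tube by such intervals and insert Eq. (17) in $\frac12\mathbb E\langle\nabla\mu,\nabla\tilde\mu\rangle$. This gives Eq. (16) without the two explicit factors of $Q$.

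To restore them, expand $Q=\sum_n\pi_n\tau^n$. The coefficients are nonnegative, with $\pi_0=1-O(\sqrt\epsilon)$ and $\sum_{n\ne0}\pi_n\le\sqrt\epsilon$. The terms with $|n|>\ln L$ are negligible. For the remaining terms, w.o.p.,
$$\tau^n\tilde\mu\le2\tilde\mu,\qquad|\nabla\mu\;\tau^n\nabla\tilde\mu|\le M\epsilon\,\mu\tilde\mu .$$
Their contribution lies within the error in Eq. (16), which is now proved.

We next turn Eq. (16) into an estimate in norm. Write $\delta F=F-\mathbb EF$ and $\Psi(a,s)=(\delta F,e^{-aN-sB}\delta F)$. The operators $N$ and $B$ commute and are nonnegative, so $|\partial_a\Psi|\le CL^{2/3}/a$. Equations (4) and (16) then give
$$|\partial_s\Psi-\beta^2\epsilon\,\partial_a\Psi|\le M\epsilon^{5/4}L^{2/3}/a+C .$$
For $0<s\le\epsilon$ and $0\le u\le2s$, put $\psi(u)=\Psi\big(2s\epsilon+(2s-u)\beta^2\epsilon,\ u\big)$. The last inequality gives $|d\psi/du|\le M\epsilon^{1/4}L^{2/3}/s$. Therefore
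$$\big\|\big(e^{-s\epsilon N-sB}-e^{-s\epsilon(1+\beta^2)N}\big)\delta F\big\|_2^2=\psi(2s)-2\psi(s)+\psi(0)\le M\epsilon^{1/4}L^{2/3}.\tag{18}$$
The first operator on the left does not depend on the temperature, while the second does.

Suppose that $\beta<\beta'$. Regard $F$ and $F'$ as functionals of the same noise, and set $\Phi(a)=(\delta F,e^{-aN}\delta F')$. This is their covariance at $\rho_1=e^{-a}$. Evaluate $(\delta F,e^{-s\epsilon N-sB}\delta F')$ twice, applying Eq. (18) once to $F$ and once to $F'$. Comparing the results gives
$$|\Phi(a)-\Phi(\vartheta a)|\le M\epsilon^{1/8}L^{2/3}\quad\text{for }0<a\le\epsilon^2,\qquad \vartheta=\frac{1+\beta^2}{1+\beta'^2}<1 .$$
It takes $O(\ln L)$ such steps to go from $a=\epsilon^2$ to $a\le L^{-2}$. At the lower end, Eqs. (5) and (10) give $|\Phi(a)-\Phi(0)|\le CaL^{5/3}\le1$. At the upper end, Eq. (14) gives $\Phi(\epsilon^2)\le L^{1/2}+Ce^{-\sqrt k}L^{2/3}$. Thus $\Phi(0)\le Mk^{-1/32}L^{2/3}$. The covariance increases with $\rho_1$, so
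$$0\le\operatorname{Cov}(F,F')\le L^{2/3-c/\ln\ln L}.\tag{19}$$
The case $\beta>\beta'$ is symmetric. If $\beta=\beta'$ and $\rho_1<1$, Eq. (14) directly bounds the covariance by $L^{1/2}+C\rho_1^kL^{2/3}$, and Eq. (19) holds again.

Equation (19) is uniform in the spatial positions of all four end points. Indeed, moving the end points of one path amounts, up to an additive constant, to translating and shearing its noise. These unitary operations commute with $N$ and $B$, so they preserve Eqs. (14) and (18).

The fourth step *amplifies this weak decorrelation to the exact exponent*. Put $\Lambda=\ln\ln L$. Suppose we have $0<\gamma\le\frac1{24}$ and $\ell_*$ with $\ell_*^\gamma\ge2$, such that the following holds. Whenever an unprimed and a primed path cross the same slab, of thickness $d\in[\ell_*,L]$, with arbitrary end points, their free energies satisfy
$$\operatorname{Cov}\le d^{2/3-4\gamma}.\tag{20}$$

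Let the two paths of length $L$ also have arbitrary end points, and apply Eq. (12) to each in its own sheared frame. Only points in both tubes matter. For $\ell>2\ell_*^2$, choose $\ell_m=\ell/2$ and $\ell_j=\ell_{j+1}^{1-\gamma}$, going down until $\ell_*\le\ell_0\le\ell_*^2$. Then $K_j=\ell_{j+1}^\gamma\ge2$ and $m\le\Lambda/\gamma$.

Free energies have nonnegative Malliavin derivatives. So Eq. (5) and the chain rule bound $\operatorname{Cov}(\chi_j,\chi_j')$ by the product of the Lipschitz constants times the sum of the covariances of the arguments. This is a form of Newman's inequality [21]. There are at most $CK_j^{4/3}$ pairs of arguments, and Eq. (20) gives
$$|\operatorname{Cov}(\chi_j,\chi_j')|\le C\ell_j^{-2/3}\cdot K_j^{4/3}\cdot\ell_{j+1}^{2/3}K_j^{-4}=CK_j^{-2}.$$
Together with Eq. (12), this yields $\mathbb E\chi_j\chi_j'\le MK_j^{-4/3}$, the same bound as for independent paths. The pairs $(\chi_j,\chi_j')$ depend on disjoint slabs, so their averages multiply:
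$$\mathbb E\,\mu(t,x)\mu'(t,x)\le M^{1+\Lambda/\gamma}\,\ell_*^3\,\ell^{-4/3}.\tag{21}$$
For $1\le\ell\le2\ell_*^2$, the same bound follows from Eq. (8). Integrating over the tube gives
$$\operatorname{Cov}(F,F')\le\mathcal I(\rho_1)\le M^{1+\Lambda/\gamma}\,\ell_*^3\,L^{1/3}.\tag{22}$$

We use this implication twice. By Eq. (19), the hypothesis (20) holds with $\gamma=c/\Lambda$ and $\ell_*=e^{\Lambda^2}$. Equation (22) then bounds the covariance by $L^{1/3}e^{C\Lambda^3}$. This is at most $L^{1/2}$ for all large $L$ and all end points. Hence Eq. (20) also holds with $\gamma=\frac1{24}$ and a constant $\ell_*$. A second use of Eq. (22) gives $\mathcal I(\rho_1)\le L^{1/3}e^{C\Lambda^2}$, and the theorem is proved. ∎

To summarize, any fixed change of temperature or of potential reduces the mean overlap of two long paths to that of independent paths, up to a subpolynomial factor. The residual free energy correlation has exponent $1/3$ in both cases. This confirms the conjecture of Ref. [4] and rules out an $L^{-4/3}$ decay. The convexity argument for the lower bound is not tied to the continuum. On a Berker lattice with any integer branching $b$ and Gaussian bonds of variance $\sigma_1^2$, it gives $\operatorname{Cov}(F,F')\ge\rho_1\sigma_1^2L^{1-\ln b/\ln2}$, which is the accidental term of Ref. [4].

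Two questions are left open. We expect the factor $e^{C(\ln\ln L)^2}$ to be an artifact of the loss incurred at each scale, but we have not removed it. Our constants also depend on $\beta-\beta'$ and $1-\rho_1$, so the theorem does not determine the overlap length or the shape of the crossover from strong to weak correlation.

---

[1] A. J. Bray and M. A. Moore, Phys. Rev. Lett. **58**, 57 (1987).

[2] D. S. Fisher and D. A. Huse, Phys. Rev. B **43**, 10728 (1991).

[3] M. Sales and H. Yoshino, Phys. Rev. E **65**, 066131 (2002).

[4] R. A. da Silveira and J.-P. Bouchaud, Phys. Rev. Lett. **93**, 015901 (2004); cond-mat/0310706.

[5] S. Chatterjee, *Superconcentration and Related Topics* (Springer, 2014).

[6] S. Ganguly and A. Hammond, *Stability and chaos in dynamical last passage percolation*, arXiv:2010.05837.

[7] D. Ahlberg, M. Hillairet, and E. Toropova, *Noise sensitivity in last-passage percolation*, arXiv:2601.05361.

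[8] S. Ganguly, V. Ginsburg, and Z. Himwich, *Temperature chaos in directed polymers*, arXiv:2607.18194.

[9] T. Alberts, K. Khanin, and J. Quastel, J. Stat. Phys. **154**, 305 (2014); T. Alberts, C. Janjigian, F. Rassoul-Agha, and T. Seppäläinen, arXiv:2208.11255.

[10] I. Corwin and P. Ghosal, Duke Math. J. **169**, 1329 (2020), and Electron. J. Probab. **25**, no. 66 (2020); G. Amir, I. Corwin, and J. Quastel, Comm. Pure Appl. Math. **64**, 466 (2011).

[11] X. Wu, *Applications of optimal transport to Dyson Brownian motions and beyond*, arXiv:2412.17389. We use the main theorem of Sec. 2, applied to the top curve of the KPZ line ensemble.

[12] S. Groathouse, F. Rassoul-Agha, T. Seppäläinen, and E. Sorensen, *Jointly invariant measures for the Kardar–Parisi–Zhang equation*, arXiv:2309.17276.

[13] J. Quastel and S. Sarkar, J. Amer. Math. Soc. **36**, 251 (2023); B. Virág, arXiv:2008.07241.

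[14] I. Corwin and A. Hammond, Invent. Math. **195**, 441 (2014); I. Corwin and X. Sun, Electron. Commun. Probab. **19**, no. 49 (2014).

[15] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed. (Springer, 2006).

[16] Y. Gu and F. Pu, *Spatial decorrelation of KPZ from narrow wedge*, arXiv:2506.23065.

[17] Y. Hu, J. Theoret. Probab. **10**, 835 (1997).

[18] M. Balázs, O. Busani, and T. Seppäläinen, Forum Math. Sigma **8**, e46 (2020).

[19] C. Garban, G. Pete, and O. Schramm, Acta Math. **205**, 19 (2010).

[20] M. Foondun, D. Khoshnevisan, and P. Mahboubi, Stoch. Partial Differ. Equ. Anal. Comput. **3**, 133 (2015).

[21] C. M. Newman, Commun. Math. Phys. **74**, 119 (1980).
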